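\documentclass[fleqn,a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\<{\langle}
\def\>{\rangle}
\def\eps{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dv}{div}

\title{\bf Langevin Dynamics in Bounded Domains: Hypercontractivity and Decay of Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the kinetic Fokker--Planck semigroup in a bounded domain with reflecting walls is hypercontractive. Hence relative entropy decays exponentially for every initial law of finite entropy. The rate is at least a constant times $\min(\gamma,1/\gamma)$, where $\gamma$ is the friction, and this order is optimal. No convexity is assumed. The result covers specular, Maxwell and Cercignani--Lampis reflection in Lipschitz domains, including systems of hard spheres, and every reciprocal wall law in $C^{1,\theta}$ domains. For bounce-back reflection in a square we show that it fails, although the $L^2$ decay is still exponential.
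\end{abstract}

\noindent{\bf 2020 Mathematics Subject Classification}: 35Q84, 60H10, 47D07, 82C40.

\section{Introduction, framework and main results}

This paper concerns convergence in relative entropy for the kinetic Fokker--Planck equation in a vessel with reflecting walls. Without walls, exponential decay of entropy goes back to Villani \cite{V}, who also noted that a satisfactory theory for bounded domains was missing. Such a theory now exists in $L^2$. The corresponding problem for entropy has, as far as we know, remained open, even for specular reflection at a smooth non-convex wall. We solve it by proving the stronger property of hypercontractivity. We start with the framework.

The process $Z=(X,V)$ solves, for a friction $\gamma>0$ and a Brownian motion $B$ in $\R^d$,
\begin{equation}\label{sde}
\left\{\begin{array}{l}
dX(t)=V(t)\,dt,\\[1mm]
dV(t)=-\big(\nabla U(X(t))+\gamma V(t)\big)dt+\sqrt{2\gamma}\,dB(t),
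\end{array}\right.
\end{equation}
as long as $X(t)\in\Omega$. Our first hypothesis is:\medskip

\noindent(H1) $\Omega\subset\R^d$ is bounded, open and connected, with Lipschitz boundary, and $U\in C^2(\R^d)$.\medskip

Let $M$ be the standard Gaussian density on $\R^d$. Put $m(x,v)=c_Ue^{-U(x)}M(v)$, where $c_U$ makes $\mu:=m\,dx\,dv$ a probability measure on $\Omega\times\R^d$. Let $\sigma$ be the surface measure of $\partial\Omega$. At $\sigma$-a.e.\ $x$ the boundary is differentiable, with outer unit normal $n=n(x)$. Using only such points, we define
$$
\Sigma_\pm=\{(x,v):\ \pm v\cdot n(x)>0\},\qquad \nu(dx,dv)=|v\cdot n(x)|\,m(x,v)\,\sigma(dx)\,dv .
$$
When $Z$ arrives at $(x,v)\in\Sigma_+$, its velocity is replaced by a random $v'$ with law $k(x,v;\cdot)$, and \eqref{sde} is restarted. We call $(x,v,v')$ a \emph{collision}. On the wall law $k$ we assume:\medskip

\noindent(H2) $k(x,v;dv')$ is a probability kernel with $k(x,v;\{v'\cdot n(x)<0\})=1$ for $(x,v)\in\Sigma_+$. The measure
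$$
\Pi(dx,dv,dv'):=1_{\Sigma_+}(x,v)\,\nu(dx,dv)\,k(x,v;dv')
$$
is invariant under $(x,v,v')\mapsto(x,-v',-v)$.

\begin{Remark}\label{laws}\em
(H2) is the usual reciprocity condition for a wall at temperature one. Write $v_\parallel=v-(v\cdot n)n$. The following laws satisfy it.

(i) Specular reflection, $v'=R_xv:=v-2(v\cdot n)n$, and bounce-back, $v'=-v$.

(ii) The Cercignani--Lampis law $\kappa_{\beta,\lambda}$ \cite{CL}, with $\beta\in(-1,1]$ and $\lambda\in[0,1)$:
\begin{equation}\label{cl}
v'_\parallel=\beta v_\parallel+\sqrt{1-\beta^2}\,G_\parallel,\qquad
v'\cdot n=-\big|(\lambda\,v\cdot n,0)+\sqrt{1-\lambda^2}\,G'\big|,
\end{equation}
where $G\in\R^d$ and $G'\in\R^2$ are independent standard Gaussian vectors. Indeed, under $\Pi$ and given $x$, the pair $(v_\parallel,v'_\parallel)$ is centered, Gaussian and exchangeable. The pair $(v\cdot n,-v'\cdot n)$ is independent of it and consists of the norms of an exchangeable Gaussian pair in $\R^2$. The case $\beta=\lambda=0$ is diffuse reflection.

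(iii) Mixtures of these laws with weights depending on $x$. Maxwell's law is a mixture of specular and diffuse reflection.
\end{Remark}

For specular reflection in smooth domains the process was constructed in \cite{BJ}. In our generality we shall prove the following.

\begin{Proposition}\label{proc}
Assume $(H1)$ and $(H2)$, and let $Z(0)$ have law $\mu$. Almost surely, $Z$ arrives at the wall only through $\Sigma_+$, and the collision times do not accumulate. The process $Z$ is stationary, and the collision times, marked by the collisions, have intensity $dt\otimes\Pi$. On $[0,1]$ the process $\hat Z(t):=(X(1-t),-V((1-t)-))$ has the same law as $Z$.
\end{Proposition}

Thus $P_tg(z):=\E[g(Z(t))\mid Z(0)=z]$ is a Markov semigroup on each $L^p(\mu)$, and $\mu$ is invariant. If $Z(0)$ has law $g\mu$, then $Z(t)$ has law $(P_t^*g)\mu$. For bounded $g$, It\^o's formula shows that $F=(P_t^*g)\,m$ is a weak solution of
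\begin{equation}\label{kfp}
\partial_tF+v\cdot\nabla_xF-\nabla U\cdot\nabla_vF=\gamma\dv_v(\nabla_vF+vF)\quad\mbox{in }\Omega\times\R^d,
\end{equation}
whose incoming flux is the image of its outgoing flux under $k$. This is the solution we study. We write $\Ent(g)=\mu(g\log g)$ for a probability density $g$, and $\|\cdot\|_{p\to q}$ for the operator norm from $L^p(\mu)$ to $L^q(\mu)$.

\begin{Remark}\em
The closest earlier results are the following.

(i) \emph{Without walls.} Entropy decay was proved in \cite{V} for potentials with bounded Hessian under a logarithmic Sobolev inequality. Wang \cite{W} obtained hypercontractivity from a Harnack inequality and a contractive coupling. For convex potentials, Lu \cite{Lu} found the sharp entropy rate, and Li and Lu \cite{LL} proved hypercontractivity by means of a space-time logarithmic Sobolev inequality; see also \cite{LL2}. These arguments need a bound on the derivative of the force, at least from one side. A non-convex wall admits no such bound.

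(ii) \emph{With walls.} Exponential decay in $L^2$ is proved under various assumptions in \cite{N,BCMT,DHHM,Zh}. Sharp $L^2$ rates for specular reflection in convex domains are given in \cite{DFZ}, with an extension to walls whose second fundamental form is bounded below. For Maxwell's law in smooth domains, Carrapatoso and Mischler \cite{CM} prove smoothing and exponential convergence in weighted $L^p$ spaces. These estimates involve a weighted norm of the initial datum. They do not bound the entropy at time $t$ by a small multiple of the initial entropy.
\end{Remark}

For our main result we assume in addition:\medskip

\noindent(H3) At least one of the following holds.
\begin{enumerate}
\item[(i)] $k(x,v;\cdot)=(1-\alpha(x))\,\delta_{R_xv}+\alpha(x)\,\kappa_{\beta,\lambda}(x,v;\cdot)$, with $\alpha:\partial\Omega\to[0,1]$ measurable, $\beta\in(-1,1]$ and $\lambda\in[0,1)$.
\item[(ii)] $\partial\Omega$ is of class $C^{1,\theta}$ for some $\theta\in(0,1)$.
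\end{enumerate}

Throughout, $C$ denotes constants depending only on $\Omega$, $U$ and, in case (i), on $\beta$ and $\lambda$. They never depend on $\gamma$.

\begin{Theorem}\label{main}
Assume $(H1)$--$(H3)$. For every $\gamma>0$ there is a time $0<T\le C(\gamma+\gamma^{-1})$ such that
\begin{equation}\label{hyper}
\|P_T\|_{2\to4}\le1 .
\end{equation}
\end{Theorem}

Under the same hypotheses and with the same $T$, this has the following consequences.

\begin{Corollary}\label{ent}
For every probability density $g$ with $\Ent(g)<\infty$ and all $t\ge0$,
$$
\Ent(P_t^*g)\le2^{-\lfloor t/T\rfloor}\Ent(g)\le2\exp\Big(-\frac{\gamma t}{C(1+\gamma^2)}\Big)\Ent(g).
$$
\end{Corollary}

\begin{Corollary}\label{gross}
If $1<p<q<\infty$ and $q-1\le(3/2)^{\lfloor t/T\rfloor}(p-1)$, then $\|P_t\|_{p\to q}\le1$.
\end{Corollary}

Configuration spaces of hard spheres are neither convex nor smooth, but the theorem applies to them.

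\begin{Corollary}\label{spheres}
Consider $N$ equal balls of radius $r$ in a cube, moving by \eqref{sde} with $U\in C^2$ and colliding elastically with each other and with the faces. For all but finitely many $r>0$, Theorem \ref{main} and Corollaries \ref{ent} and \ref{gross} hold on every connected component of the configuration space.
\end{Corollary}

Finally, (H3) cannot be omitted.

\begin{Theorem}\label{counter}
Let $\Omega=(0,1)^2$, $U=0$, and let $k$ be the bounce-back law. For all $\gamma>0$ and $t>0$,
$$
\sup_g\frac{\Ent(P_t^*g)}{\Ent(g)}=1,
$$
where $g$ runs over the non-constant bounded probability densities.
\end{Theorem}

\begin{Remark}\em
(i) Exponential decay in $L^2(\mu)$ holds under (H1) and (H2) alone (Proposition \ref{gap}). So at a corner the decay of entropy depends on the wall law, whereas $L^2$ decay does not.

(ii) The order $\gamma+\gamma^{-1}$ is optimal (Example \ref{sharp}). Our constants are not explicit and depend on the dimension, in particular on $N$ in Corollary \ref{spheres}. We do not address uniqueness of weak solutions of \eqref{kfp} in Lipschitz domains.
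\end{Remark}

The proof changes the law of the stationary path by a density $a(Z(0))b(Z(1))$. The marginals of the new law form the forward--backward interpolation used in \cite{LL}. We estimate them by Girsanov densities in both directions of time, an idea due to F\"ollmer \cite{F}. The main new point is that, in case (H3)(i), the same entropy cost also controls the total momentum transferred by the wall. The wall then acts as a force of finite mass, which can be tested against functions that are Lipschitz in $v$. A coupling by change of measure for the process without walls provides enough such functions. No regularity of solutions at the boundary is needed.

Proposition \ref{proc} is proved in Section 2. Section 3 contains the estimates valid for all wall laws, and Section 4 those which need (H3). Theorem \ref{main} and its corollaries are proved in Section 5. Section 6 treats optimality and Theorem \ref{counter}.

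\section{The confined process}

Modifying $U$ away from $\overline\Omega$, we may assume that it has compact support. A solution of \eqref{sde} in all of $\R^{2d}$, without walls, is called \emph{free}. For $z=(x,v)$ let ${\bf P}_z$ be the law on $C(\R;\R^{2d})$ under which $(X(t),V(t))_{t\ge0}$ and $(X(-t),-V(-t))_{t\ge0}$ are independent free solutions starting at $(x,v)$ and $(x,-v)$. Define the $\sigma$-finite measure ${\bf P}=\int_{\R^{2d}}{\bf P}_z\,m(z)\,dz$. By \emph{reversal} we mean reversing time and the sign of the velocity.

\begin{Lemma}\label{rice}
${\bf P}$ is invariant under time shifts and under reversal. For measurable $\Phi\ge0$,
\begin{equation}\label{ricef}
\int\sum_{t:\,X(t)\in\partial\Omega}\Phi(t,Z(t+\cdot))\,d{\bf P}
=\int_\R dt\int_{\Sigma_+\cup\Sigma_-}\nu(dz)\int\Phi(t,Z)\,d{\bf P}_z .
\end{equation}
\end{Lemma}

\noindent{\bf Proof}. Let ${\bf P}^0_z$ and ${\bf P}^0$ be the same measures for the equation without force, with $m$ replaced by $c_UM$. Let $W$ be a stationary Ornstein--Uhlenbeck process and $S(t)=\int_0^tW(s)ds$. Then ${\bf P}^0$ is the law of $(x+S,W)$, where $x$ is distributed according to $c_U\,dx$. It is therefore invariant under shifts and reversal.

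For fixed $W$, the map $(t,y)\mapsto y-S(t)$ from the rectifiable set $\R\times\partial\Omega$ to $\R^d$ is locally Lipschitz and has Jacobian $|W(t)\cdot n(y)|$. The preimages of $x$ correspond to the times at which $x+S(t)\in\partial\Omega$. The area formula and the stationarity of $W$ give \eqref{ricef} for ${\bf P}^0$ and ${\bf P}_z^0$, with $e^U\nu$ in place of $\nu$.

Let $s\le0\le t$. By Girsanov's theorem, applied to each half of the path, we have ${\bf P}_z=e^{U(x)}\Lambda_{s,t}\,{\bf P}_z^0$ on the window $[s,t]$, where
$$
\log\Lambda_{s,t}=-\frac{U(X(s))+U(X(t))}2-\frac1{2\gamma}\int_s^t\nabla U(X)\cdot dV-\frac1{4\gamma}\int_s^t|\nabla U(X(u))|^2du .
$$
The first integral is a Riemann--Stieltjes integral, since $\nabla U(X)$ is $C^1$ in time. Hence ${\bf P}=\Lambda_{s,t}{\bf P}^0$ on $[s,t]$. The expression for $\Lambda$ is compatible with shifts and reversal, so ${\bf P}$ inherits both invariances.

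Suppose $\Phi$ vanishes for $|t|>l$ and depends on the path only through $[-l,l]$. The formula for ${\bf P}^0$, applied to $\Phi(t,\cdot)\Lambda_{-2l-t,2l-t}$, is then \eqref{ricef}. A monotone class argument gives the general case. $\Box$\bigskip

\noindent{\bf Proof of Proposition \ref{proc}}. Since $\nu$ is finite, \eqref{ricef} shows that ${\bf P}$-a.e.\ path meets $\partial\Omega$ at a locally finite set of times, and always in $\Sigma_+\cup\Sigma_-$. As $X$ is $C^1$, it leaves $\Omega$ at a point of $\Sigma_+$ and enters at a point of $\Sigma_-$.

The visits to $\Omega$ have finite duration. Indeed, let $q(z)={\bf P}_z(X(t)\in\Omega\ \forall t\ge0)$. The law of $X(1)$ has full support, so $q<1$ everywhere. Shift invariance gives
$$
\mu(q)=\lim_{s\to\infty}{\bf P}(X(t)\in\Omega\ \forall t\ge-s)=\int q(x,v)\,q(x,-v)\,d\mu .
$$
Thus $q=0$ a.e., and the claim follows by shifts and reversal.

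Let ${\bf n}$ be the finite measure on excursions $e$ obtained by starting a free solution from $\nu|_{\Sigma_-}$ and stopping it at its first return $\ell=\ell(e)$ to $\partial\Omega$. By \eqref{ricef}, the pairs (entrance time, excursion) have intensity $dt\otimes{\bf n}$ under ${\bf P}$. Reversal sends $(t,e)$ to $(-t-\ell(e),\hat e)$, where $\hat e$ is the reversed excursion. Hence ${\bf n}$ is invariant under $e\mapsto\hat e$. In particular the end point of $e$ has distribution $\nu|_{\Sigma_+}$.

Considering the excursion which contains time $0$, we also obtain the following. The measure ${\bf n}(de)1_{\{0<s<\ell(e)\}}ds$ has mass one, and under it $e(s+\cdot)$ is a free solution with initial law $\mu$, stopped at the wall.

Given an excursion $e_j$, apply $k$ to its end point and start a new excursion $e_{j+1}$. By (H2), $k$ maps $\nu|_{\Sigma_+}$ to $\nu|_{\Sigma_-}$, so ${\bf n}$ is invariant for this Markov chain. Let ${\bf N}$ be the finite measure of the stationary chain $(e_j)_{j\in\Z}$. The collision between $e_0$ and $e_1$ has distribution $\Pi$. Given this collision, $e_0$ and $e_1$ are independent, with law ${\bf n}$ conditioned on the end point and on the starting point respectively. By (H2) and the symmetry of ${\bf n}$, the pair $(\hat e_1,\hat e_0)$ has the same distribution as $(e_0,e_1)$. Therefore $(\hat e_{-j})_{j\in\Z}$ has distribution ${\bf N}$.

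By Poincar\'e recurrence, $\sum\ell(e_j)$ diverges in both directions. Concatenate the $e_j$ and place the origin of time at $e_0(s)$, under the probability measure $1_{\{0<s<\ell(e_0)\}}ds\,d{\bf N}$. This is the suspension flow over the chain. It is stationary and invariant under reversal, and its collisions have intensity $dt\otimes\Pi$. By the preceding paragraphs, its restriction to $t\ge0$ is the confined process with initial law $\mu$. $\Box$

\section{Change of measure and time reversal}

In this section only (H1) and (H2) are assumed. Let $\P$ be the law of the stationary process. Fix measurable functions $a,b$, bounded above and below by positive constants, with $\mu(aP_1b)=1$. Set
$$
\Q:=a(Z(0))\,b(Z(1))\,\P,\qquad a_t:=P_t^*a,\qquad b_t:=P_{1-t}b,\qquad h_t:=a_tb_t .
$$
Under $\Q$ the law of $Z(t)$ is $h_t\mu$, $0\le t\le1$. Define
\begin{equation}\label{HD}
H:=\E_\Q\log\frac{d\Q}{d\P},\quad H_t:=\Ent(h_t),\quad D:=2H-H_0-H_1,\quad J:=(\gamma+\gamma^{-1})D .
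\end{equation}
Our aim is the bound $H\le C(1+J)$, with $C$ independent of $a$ and $b$.

By Proposition \ref{proc}, the law of $\hat Z$ under $\Q$ has the same form as $\Q$, with $a,b$ replaced by $b(x,-v),a(x,-v)$. It has the same $H$ and $D$, while $H_0$ and $H_1$ are exchanged. So each estimate for $Z$ has a reversed version.

Let $O=(0,1)\times\Omega$ and $f(t,x,v)=h_t(x,v)m(x,v)$. Then $f$ is a probability density on $O\times\R^d$. Let $(x_j,v_j,v_j')$ be the collisions and $t_j$ their times. We write
$$
\<g\>:=\int_{O\times\R^d}gf\,dt\,dx\,dv,\qquad \pi(g):=\E_\Q\sum_{0<t_j<1}g(t_j,x_j,v_j,v_j').
$$
Since $d\Q/d\P$ is bounded, functions of polynomial growth in the velocities are integrable for both measures.

\begin{Lemma}\label{basic}
(i) If $\Xi$ is an integrable functional of $Z|_{[0,1]}$ with $\E[e^\Xi\mid Z(0)]\le1$, then $\E_\Q\Xi\le D$.

(ii) $H_t\ge H-D$ for all $t\in[0,1]$.
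\end{Lemma}

\noindent{\bf Proof}. (i) By Jensen's inequality,
$$
\E_\Q\Xi+H_0-H\le\log\E\big[e^\Xi h_0(Z(0))\big]\le0 .
$$
Taking $\Xi=0$ and reversing time gives $H_1\le H$. Hence $H-H_0\le D$.

(ii) On $[0,t]$ the density of $\Q$ is $a(Z(0))b_t(Z(t))$. So $b_0(Z(0))/b_t(Z(t))$ has $\Q$-expectation one, and Jensen's inequality gives
$$
\E_\Q\log b_t(Z(t))\ge\E_\Q\log b_0(Z(0))=H_0-\E_\Q\log a(Z(0)).
$$
The reversed version is $\E_\Q\log a_t(Z(t))\ge H_1-\E_\Q\log b(Z(1))$. Adding the two, we get $H_t\ge H_0+H_1-H=H-D$. $\Box$\bigskip

Call $\varphi\in C([0,1]\times\overline\Omega\times\R^d)$ \emph{admissible} if it vanishes for $t$ near $0$ and $1$, and if $\varphi$, $\partial_t\varphi$, $\nabla_x\varphi$, $\nabla_v\varphi$, $\nabla_v^2\varphi$ are continuous on $O\times\R^d$ and bounded by a polynomial in $|v|$. Put
$$
Y=\partial_t+v\cdot\nabla_x-\nabla U\cdot\nabla_v,\qquad L=\Delta_v-v\cdot\nabla_v,\qquad[\varphi]=\varphi(t,x,v')-\varphi(t,x,v).
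$$

\begin{Lemma}\label{fb}
For every admissible $\varphi$,
\begin{align}
|\<Y\varphi\>+\pi([\varphi])|&\le2\sqrt J\,\<|\nabla_v\varphi|^2\>^{1/2},\label{Y}\\
|\<L\varphi\>|&\le2\sqrt J\,\<|\nabla_v\varphi|^2\>^{1/2}.\label{L}
\end{align}
\end{Lemma}

\noindent{\bf Proof}. Let $\mathcal M=\int_0^1\nabla_v\varphi(t,Z(t))\cdot dB(t)$. For $s\in\R$ apply Lemma \ref{basic}(i) to the Girsanov exponent $\Xi=s\mathcal M-\frac{s^2}2\int_0^1|\nabla_v\varphi(t,Z(t))|^2dt$. Optimizing in $s$ gives
$|\E_\Q\mathcal M|^2\le2D\<|\nabla_v\varphi|^2\>$.
It\^o's formula, applied between successive collisions, yields
$$
0=\int_0^1(Y+\gamma L)\varphi(t,Z(t))\,dt+\sum_{0<t_j<1}[\varphi](t_j,x_j,v_j,v_j')+\sqrt{2\gamma}\,\mathcal M .
$$
This proves the inequality
$$
\big|\gamma\<L\varphi\>\pm\big(\<Y\varphi\>+\pi([\varphi])\big)\big|\le2\sqrt{\gamma D}\,\<|\nabla_v\varphi|^2\>^{1/2}
$$
with the plus sign. For the minus sign, apply it to $\hat Z$ and $\varphi(1-t,x,-v)$. This changes the signs of $Y$ and of the jumps, and leaves $L$ unchanged. Taking half the difference and half the sum, we obtain \eqref{Y} and \eqref{L}, because $\gamma D\le J$ and $D/\gamma\le J$. $\Box$

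\begin{Lemma}\label{fisher}
We have $\nabla_vh\in L^2(dt\otimes\mu)$, and
\begin{equation}\label{mom}
\<|\nabla_v\log h|^2\>\le4J,\qquad \<|v|^2\>+\|\nabla_vf\|_{L^1(O\times\R^d)}\le C(1+J).
\end{equation}
\end{Lemma}

\noindent{\bf Proof}. The operator $L$ is self-adjoint in $L^2(dt\otimes\mu)$, with core $C_c^\infty(O\times\R^d)$ and quadratic form $-\|\nabla_v\varphi\|^2$. As $h$ is bounded, \eqref{L} gives $|\int hL\varphi\,dt\,d\mu|\le{\rm const}\,\|(-L)^{1/2}\varphi\|$ on the domain of $L$. By the spectral theorem $h$ lies in the form domain. So does $\log h$, since $h$ is bounded away from zero. By density, \eqref{L} gives
$$
\Big|\int\nabla_vh\cdot\nabla_v\varphi\,dt\,d\mu\Big|\le2\sqrt J\,\<|\nabla_v\varphi|^2\>^{1/2}
$$
on the form domain. The choice $\varphi=\log h$ proves the first bound.

Gaussian integration by parts gives $\<|v|^2\>=d+\<v\cdot\nabla_v\log h\>$, whence $\<|v|^2\>\le2d+4J$. Finally, $\|\nabla_vf\|_{L^1}=\<|\nabla_v\log h-v|\>$. $\Box$\bigskip

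These estimates already give decay in $L^2$, by the space-time Poincar\'e method of \cite{AAMN,DHHM}. We use Ne\v{c}as' inequality \cite[Chapter IV]{BF}: on a bounded connected Lipschitz domain $O$, every $\rho\in L^2(O)$ satisfies
\begin{equation}\label{necas}
\inf_{c\in\R}\|\rho-c\|_{L^2(O)}\le C_O\|\nabla\rho\|_{H^{-1}(O)} .
\end{equation}

\begin{Proposition}\label{gap}
Assume $(H1)$ and $(H2)$. For $g\in L^2(\mu)$ with $\mu(g)=0$,
$$
\|P_1g\|_2^2\le\Big(1-\frac1{C(\gamma+\gamma^{-1})}\Big)\|g\|_2^2 .
$$
\end{Proposition}

\noindent{\bf Proof}. We may assume that $g$ is bounded. Take $a=1$ and $b=1+\eps g$ with $\eps$ small. Then $h\le2$, $H=H_1$ and $D=H_1-H_0$. Let $\rho(t,x)=\int h_tM\,dv$, and let $\|\cdot\|$ be the norm of $L^2(dt\otimes\mu)$. The Gaussian Poincar\'e inequality and \eqref{mom} give $\|h-\rho\|^2\le\|\nabla_vh\|^2\le8J$.

For $\zeta=(\zeta_0,\zeta')\in C_c^\infty(O;\R^{1+d})$ put $\varphi=e^U(\zeta_0+v\cdot\zeta')$. Then $[\varphi]=0$ and $\int Y\varphi\,M\,dv=e^U\dv_{t,x}\zeta$. By \eqref{Y},
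$$
c_U\Big|\int_O\rho\dv_{t,x}\zeta\,dt\,dx\Big|\le|\<Y\varphi\>|+\|h-\rho\|\,\|Y\varphi\|\le C\sqrt J\,\|\zeta\|_{H^1(O)} .
$$
Since $h$ has mean one, \eqref{necas} now gives $\|h-1\|^2\le CJ$. By Lemma \ref{basic}(ii),
$$
H_1\le D+\int_0^1H_t\,dt\le D+\|h-1\|^2\le C(\gamma+\gamma^{-1})(H_1-H_0).
$$
As $\eps\to0$, we have $2H_1/\eps^2\to\|g\|_2^2$ and $2H_0/\eps^2\to\|P_1g\|_2^2$. $\Box$

\section{Estimates at the wall}

We keep the notation of Section 3 and fix $\chi\in C_c^\infty(0,1)$ with $0\le\chi\le1$ and $\int\chi\,dt\ge1/2$. In case (H3)(i) we bound the momentum transferred by the wall. In case (H3)(ii) we show that $f$ does not concentrate near the wall.

\begin{Proposition}\label{momentum}
Under $(H1)$ and $(H3)(i)$, $\ \pi(\chi|v'-v|)\le C(1+J)$.
\end{Proposition}

\noindent{\bf Proof}. Since $\Omega$ is Lipschitz, there is $\xi\in C_c^\infty(\R^d;\R^d)$ with $\xi\cdot n\le-1$ $\sigma$-a.e.\ (glue the inward directions of the boundary charts by a partition of unity). Take $\varphi=\chi(t)\,\xi(x)\cdot v$ in \eqref{Y}. Since $|Y\varphi|\le C(1+|v|^2)$, \eqref{mom} gives
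\begin{equation}\label{virial}
\pi\big(\chi\,\xi\cdot(v'-v)\big)\le C(1+J).
\end{equation}
If $v'=R_xv$, then
\begin{equation}\label{spec}
\xi\cdot(v'-v)=-2(v\cdot n)(\xi\cdot n)\ge|v'-v| .
\end{equation}

Let $\mathcal A=\{v'\ne R_xv\}$ be the set of the other collisions. It is invariant under reversal, and has full measure under $\kappa_{\beta,\lambda}$ because $\lambda<1$. For $\eps\in(0,1/2]$ define
$$
\eta(x,v,v')=\frac{v'_\parallel-\beta v_\parallel}{1+\beta},\qquad g(x,v,v')=\eps|\eta|-\xi\cdot\eta-\frac12|v'\cdot n| .
$$
Let $\hat\eta,\hat g$ be the same functions evaluated at $(x,-v',-v)$. Then $\eta+\hat\eta=v'_\parallel-v_\parallel$. Therefore
\begin{align*}
|v'-v|&\le|\eta|+|\hat\eta|+|v\cdot n|+|v'\cdot n|,\\
\xi\cdot(v'-v)&\ge\xi\cdot(\eta+\hat\eta)+|v\cdot n|+|v'\cdot n|,
\end{align*}
and consequently
\begin{equation}\label{nonspec}
\eps|v'-v|\le\xi\cdot(v'-v)+g+\hat g .
\end{equation}

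Under \eqref{cl} we have $\eta=c_\beta G_\parallel$ with $c_\beta=\sqrt{1-\beta^2}/(1+\beta)$. The variable $|v'\cdot n|$ is independent of $\eta$ and, by Anderson's inequality, stochastically dominates $\sqrt{1-\lambda^2}\,|G'|$. So for $s\ge0$,
$$
\int e^{sg}\,d\kappa_{\beta,\lambda}(x,v;\cdot)\le\E e^{s\Gamma},\qquad
\Gamma:=\eps c_\beta|G|-c_\beta\,\xi\cdot G_\parallel-\tfrac12\sqrt{1-\lambda^2}\,|G'| .
$$
The mean of $\Gamma$ does not depend on $x$ or $v$, and we fix $\eps$ so small that it is negative. The tails of $\Gamma$ are Gaussian, uniformly in $x$. Hence there is $s_0>0$, depending only on $\xi,\beta,\lambda$, such that
$$
\E e^{s\Gamma}\le1+s\,\E\Gamma+Cs^2\le1,\qquad 0\le s\le s_0 .
$$

It follows that the partial products of $\exp\big(s_0\chi(t_j)(1_{\mathcal A}g)(x_j,v_j,v_j')\big)$, $j\ge1$, form a supermartingale under $\P$, conditionally on $Z(0)$. Lemma \ref{basic}(i) gives $\pi(\chi1_{\mathcal A}g)\le D/s_0$. The same argument for $\hat Z$ and $\chi(1-\cdot)$ gives $\pi(\chi1_{\mathcal A}\hat g)\le D/s_0$. Using \eqref{nonspec} on $\mathcal A$ and \eqref{spec} off $\mathcal A$, we obtain
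$$
\eps\,\pi(\chi|v'-v|)\le\pi\big(\chi\,\xi\cdot(v'-v)\big)+2D/s_0 .
$$
Now \eqref{virial} completes the proof. $\Box$\bigskip

A bounded $C^{1,\theta}$ domain has a regularized distance \cite{Li}. This is a function $\delta\in C^1(\overline\Omega)\cap C^2(\Omega)$ such that, for some $c_0>0$,
\begin{equation}\label{dist}
\begin{array}{l}
0<\delta\le1\ \mbox{in }\Omega,\qquad\delta=0\ \mbox{on }\partial\Omega,\\[1mm]
|\nabla\delta|\ge c_0\ \mbox{on }\{\delta<c_0\},\qquad|\nabla^2\delta|\le C\delta^{\theta-1}.
\end{array}
\end{equation}
The multiplier in the next proof is of the type used in \cite{CM}.

\begin{Proposition}\label{layer}
Under $(H1)$, $(H2)$ and $(H3)(ii)$, $\ \<\chi\log(1/\delta)\>\le C(1+J)$.
\end{Proposition}

\noindent{\bf Proof}. For $\eps>0$ let $\varphi=\chi\,\big((\delta+\eps)^{1-\theta}-\eps^{1-\theta}\big)\,v\cdot\nabla\delta$. The bracket lies between $0$ and $\delta^{1-\theta}$. By \eqref{dist}, $\varphi$ is admissible, $[\varphi]=0$, and uniformly in $\eps$,
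$$
|\nabla_v\varphi|\le C,\qquad Y\varphi\ge(1-\theta)\chi\,(\delta+\eps)^{-\theta}(v\cdot\nabla\delta)^2-C(1+|v|^2).
$$
Apply \eqref{Y} and \eqref{mom}, and let $\eps\to0$. This gives
\begin{equation}\label{hardy}
\<\chi\,\delta^{-\theta}(v\cdot\nabla\delta)^2\>\le C(1+J).
\end{equation}
For a.e.\ $(t,x)$, the marginal density of $f(t,x,\cdot)$ along any unit vector is bounded by $\|\nabla_vf(t,x,\cdot)\|_{L^1}$. Since $\log^+(1/|s|)$ is integrable on $\R$, it follows that
\begin{equation}\label{graze}
\Big\<1_{\{\delta<c_0\}}\log^+\frac1{|v\cdot\nabla\delta|}\Big\>\le C\|\nabla_vf\|_{L^1}\le C(1+J).
\end{equation}
On $\{\delta\ge c_0\}$ the function $\log(1/\delta)$ is bounded. On $\{\delta<c_0\}$ we combine \eqref{hardy} and \eqref{graze} with
$$
\theta\log\frac1\delta\le\delta^{-\theta}(v\cdot\nabla\delta)^2+2\log^+\frac1{|v\cdot\nabla\delta|}.\qquad\Box
$$

\section{Proof and consequences of Theorem \ref{main}}

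We gain integrability by comparison with Kolmogorov's equation in the whole space, as in \cite{PP}. The gradient bound required for this comes from a coupling by change of measure; see \cite{ATW,DRW} for the method and \cite{GW} for its kinetic form. Let $r=4d+3$ and $r'=r/(r-1)$.

\begin{Lemma}\label{resolvent}
For $\psi\in C_c^\infty(\R^{1+2d})$ there is a smooth function $u$, bounded together with its derivatives, such that
$$
u-\partial_tu-v\cdot\nabla_xu-\tfrac12\Delta_vu=\psi,\qquad\|u\|_\infty+\|\nabla_vu\|_\infty\le C\|\psi\|_{L^r(\R^{1+2d})} .
$$
\end{Lemma}

\noindent{\bf Proof}. Let $\mathcal Z^{x,v}(s)=\big(x+sv+\int_0^sB(\tau)d\tau,\ v+B(s)\big)$ and $\psi_s(t,x,v)=\E\,\psi(t+s,\mathcal Z^{x,v}(s))$. Then $u=\int_0^\infty e^{-s}\psi_s\,ds$ has bounded derivatives of all orders and solves the equation.

Fix $s>0$ and a unit vector $e$, and put $c(\tau)=(3\tau^2/s^2-4\tau/s)e$. Then
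$$
c(s)=-e,\qquad\int_0^sc\,d\tau=-se,\qquad\int_0^s|\dot c|^2d\tau=4/s .
$$
So the process started at $(x,v+\eps e)$ and driven by $B+\eps c$ meets $\mathcal Z^{x,v}$ at time $s$. By Girsanov's theorem,
$$
\psi_s(t,x,v+\eps e)=\E\Big[\psi(t+s,\mathcal Z^{x,v}(s))\exp\Big(-\eps\int_0^s\dot c\cdot dB-\frac{2\eps^2}s\Big)\Big].
$$
Differentiate at $\eps=0$ and use the Cauchy--Schwarz inequality. The Gaussian vector $\mathcal Z^{x,v}(s)$ has a density bounded by $Cs^{-2d}$, and $r\ge2$. Hence
$$
|\psi_s|+|\nabla_v\psi_s|\le C(1+s^{-1/2})\,s^{-2d/r}\,\|\psi(t+s,\cdot)\|_{L^r(\R^{2d})} .
$$
Since $(\frac12+\frac{2d}r)r'<1$, H\"older's inequality in $s$ gives the assertion. $\Box$

\begin{Proposition}\label{defective}
Assume $(H1)$--$(H3)$. The quantities in \eqref{HD} satisfy $H\le C(1+J)$, with $C$ independent of $a$ and $b$.
\end{Proposition}

\noindent{\bf Proof}. Let $w=1$ in case (H3)(i) and $w=\delta$ in case (H3)(ii). For $\psi,u$ as in Lemma \ref{resolvent}, the function $\varphi=\chi wu$ is admissible. In case (ii), $[\varphi]=0$. In case (i), $|[\varphi]|\le\|\nabla_vu\|_\infty\,\chi|v'-v|$. So \eqref{Y} and Proposition \ref{momentum} give, in both cases,
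$$
|\<Y\varphi\>|\le C(1+J)\|\nabla_vu\|_\infty .
$$
The equation for $u$ and an integration by parts in $v$ yield
\begin{align*}
\<\chi w\psi\>={}&\<\chi w\,(u-\nabla U\cdot\nabla_vu)\>+\<u\,Y(\chi w)\>-\<Y\varphi\>\\
&+\frac12\int\chi w\,\nabla_vu\cdot\nabla_vf\,dt\,dx\,dv .
\end{align*}
Here $|Y(\chi w)|\le C(1+|v|)$. By \eqref{mom} and Lemma \ref{resolvent}, $|\<\chi w\psi\>|\le C(1+J)\|\psi\|_{L^r}$. By duality,
$$
\|\chi wf\|_{L^{r'}(O\times\R^d)}\le C(1+J).
$$

Let $\Theta=(\chi w)^rf$, so that $\<\Theta^{1/(r-1)}\>=\|\chi wf\|_{L^{r'}}^{r'}$. Jensen's inequality gives
$$
\<\log^+\Theta\>\le(r-1)\log\big(1+\<\Theta^{1/(r-1)}\>\big)\le C(1+J).
$$
Since $h=f/m$ and $\chi\log(1/\chi)\le1$,
$$
\chi\log h\le\log^+\Theta+r\chi\log(1/w)+C(1+|v|^2).
$$
By \eqref{mom} and, in case (ii), Proposition \ref{layer}, we conclude that
$$
\int_0^1\chi H_t\,dt=\<\chi\log h\>\le C(1+J).
$$
Lemma \ref{basic}(ii) now gives the bound on $H$. $\Box$\bigskip

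\noindent{\bf Proof of Theorem \ref{main}}. Let $C_0\ge1$ exceed the constants in Propositions \ref{gap} and \ref{defective}. Put
$$
K=\lceil C_0(\gamma+\gamma^{-1})\rceil\ge2,\qquad p=2-1/K,\qquad p'=p/(p-1).
$$
Proposition \ref{defective} gives $H\le C_0+K(2H-H_0-H_1)$, that is,
$$
H_0+H_1\le pH+C_0/K .
$$
On the other hand, the entropy inequality $\mu(g\phi)\le\Ent(g)+\log\mu(e^\phi)$ gives
$$
pH=\mu(h_0\log a^p)+\mu(h_1\log b^p)\le H_0+H_1+p\log(\|a\|_p\|b\|_p).
$$
Hence $\|a\|_p\|b\|_p\ge e^{-C_0/K}$ whenever $\mu(aP_1b)=1$. By homogeneity, approximation and positivity of $P_1$,
$$
\|P_1\|_{p\to p'}\le e^{C_0/K}.
$$
Note that $p'/p=K/(K-1)$. For $s\ge2$, Jensen's inequality $|P_1g|^{s/p}\le P_1|g|^{s/p}$ yields $\|P_1\|_{s\to sK/(K-1)}\le e^{C_0/K}$. We apply this $K$ times. Since $(K/(K-1))^K\ge2$,
\begin{equation}\label{bounded}
\|P_K\|_{2\to4}\le e^{C_0}.
\end{equation}

The constant is removed by Glimm's argument \cite{Gl}. Choose an integer $j$, depending only on $C_0$, with $e^{C_0-j/2}\le1/2$, and set $T=(j+1)K$. Write $g\in L^2(\mu)$ as $c+g_0$ with $\mu(g_0)=0$, and put $g_1=P_Tg_0$. By \eqref{bounded} and Proposition \ref{gap},
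$$
\|g_1\|_4\le e^{C_0}\|P_{jK}g_0\|_2\le\tfrac12\|g_0\|_2 .
$$
Using $\mu(g_1)=0$ and $4cg_1^3\le2c^2g_1^2+2g_1^4$, we obtain
$$
\|P_Tg\|_4^4\le c^4+8c^2\|g_1\|_4^2+3\|g_1\|_4^4\le\big(c^2+\|g_0\|_2^2\big)^2=\|g\|_2^4.\qquad\Box
$$

\noindent{\bf Proof of Corollary \ref{ent}}. The argument is standard, cf.\ \cite{W}. Let $\phi$ be bounded with $\mu(e^\phi)=1$. By Jensen's inequality, the entropy inequality and \eqref{hyper},
\begin{align*}
\mu(\phi\,P_T^*g)&\le\tfrac12\,\mu\big(g\log\big[(P_Te^{\phi/2})^4\big]\big)\\
&\le\tfrac12\Ent(g)+2\log\|P_Te^{\phi/2}\|_4\le\tfrac12\Ent(g).
\end{align*}
The supremum of the left side over $\phi$ is $\Ent(P_T^*g)$. Now iterate, and use that entropy is non-increasing in time. $\Box$\bigskip

\noindent{\bf Proof of Corollary \ref{gross}}. Interpolate \eqref{hyper} with the contraction property in $L^\infty(\mu)$ or $L^1(\mu)$. This gives $\|P_T\|_{p\to q}\le1$ with $q=2p$ if $p\ge2$, and with $1-\frac1q=\frac32(1-\frac1p)$ if $p\le2$. In both cases $q-1\ge\frac32(p-1)$, and it remains to iterate. $\Box$\bigskip

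\noindent{\bf Proof of Corollary \ref{spheres}}. Let the cube be $(0,1)^l$, and let $r$ now denote the radius. The configuration space is $\{\varrho>r\}\subset\R^{lN}$, where $\varrho(x_1,\dots,x_N)$ is the minimum of all coordinates $x_i^s$, all numbers $1-x_i^s$, and all $\frac12|x_i-x_j|$ with $i\ne j$.

A Lipschitz semialgebraic function has only finitely many critical values in the sense of Clarke \cite{BDLS}. Let $r$ be none of those of $\varrho$. Near each point of $\{\varrho=r\}$, the function $\varrho$ then increases at a uniform rate in some fixed direction. So $\{\varrho>r\}$ is locally a Lipschitz epigraph, and each of its components satisfies (H1).

Configurations with two or more contacts form a $\sigma$-null set. At a single contact, the elastic collision is specular reflection in $\R^{lN}$. Thus (H2) and (H3)(i) hold, with $\alpha=0$. $\Box$

\section{Optimality of the rate and of the hypotheses}

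\begin{Example}\label{sharp}\em
Let $U=0$ and let the reflection be specular. Suppose that $\Ent(P_T^*g)\le\frac12\Ent(g)$ for all densities $g$, as is the case under \eqref{hyper}. Linearization at $g=1$ and duality give
\begin{equation}\label{half}
\|P_Tg\|_2^2\le\tfrac12\|g\|_2^2\qquad\mbox{if }\mu(g)=0 .
\end{equation}
The function $g=|v|^2-d$ does not jump at collisions, so $P_Tg=e^{-2\gamma T}g$. Hence $T\ge(\log2)/(4\gamma)$.

Next fix $0\ne\zeta\in C_c^\infty(\Omega)$ with mean zero, and let $g=\zeta+\gamma^{-1}v\cdot\nabla\zeta$. Then $(Y+\gamma L)g=\gamma^{-1}v\cdot\nabla^2\zeta\,v$. By It\^o's formula $\|P_Tg-g\|_2\le CT/\gamma$, while $\|g\|_2\ge\|\zeta\|_2$. So \eqref{half} forces $T\ge\gamma/C$. Altogether, $T\ge(\gamma+\gamma^{-1})/C$.
\end{Example}

Under bounce-back, a fast particle that cuts across a corner retraces a short chord many times. It leaves the corner only after its direction has changed, and the time this takes does not depend on the length of the chord. The following proof makes this precise.\bigskip

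\noindent{\bf Proof of Theorem \ref{counter}}. Let $S(s)=\pm1$ start at $1$ and change sign at each collision. Then $W=SV$ is continuous and
$$
dW=-\gamma W\,ds+\sqrt{2\gamma}\,S\,dB,
$$
so $W$ is an Ornstein--Uhlenbeck process. Put $A=W_1X_2-W_2X_1$. Since $dX=SW\,ds$, the terms containing $dX$ cancel, and
$$
dA=X_2\,dW_1-X_1\,dW_2=-\gamma A\,ds+\sqrt{2\gamma}\,S\,(X_2\,dB_1-X_1\,dB_2).
$$

Let $Z(0)$ be uniform on $(0,\eps)^2\times(R,R+1)\times(-R-1,-R)$, where $0<\eps<1<R$. Let $g_\eps$ be its density with respect to $\mu$. It is bounded, and
$$
\Ent(g_\eps)=2\log(1/\eps)+c(R)
$$
with $c(R)$ independent of $\eps$. Let $\tau$ be the first time at which $\min(W_1,-W_2)=1$. On $[0,\tau]$ we have $A\ge X_1+X_2\ge0$. Hence $A(\cdot\wedge\tau)$ is a nonnegative supermartingale, with $A(0)\le2(R+1)\eps$.

Fix $\eta\in(0,1/2)$. The law of $W$ does not depend on $\eps$, so we can fix $R$ so large that $\tau\le t$ has probability at most $\eta$ for all $\eps$. By Markov's inequality, $Z(t)$ belongs with probability at least $1-2\eta$ to the set
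$$
E_\eps=\{(x,v):\ x_1+x_2\le2(R+1)\eps/\eta\}.
$$
Moreover $\mu(E_\eps)\le2(R+1)^2\eps^2/\eta^2$. The entropy inequality with $\phi=1_{E_\eps}\log(1/\mu(E_\eps))$ gives
$$
\Ent(P_t^*g_\eps)\ge(1-2\eta)\log\frac1{\mu(E_\eps)}-\log2 .
$$
Therefore $\liminf_{\eps\to0}\Ent(P_t^*g_\eps)/\Ent(g_\eps)\ge1-2\eta$. Since $\eta$ is arbitrary and the ratio never exceeds one, the theorem follows. $\Box$

\end{document}
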